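\documentclass{llncs}

\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{lemm}{Lemma}
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{corr}[lemm]{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Own}{\mathrm{Own}}
\newcommand{\Down}{\mathrm{Down}}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\Lam}{\mathcal L}
\newcommand{\MM}{\mathfrak M}
\renewcommand{\phi}{\varphi}

\title{Covering of structures by trees:\\ Seese's conjecture in every arity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We prove Seese's conjecture for relational structures of every arity, in monadic second-order logic without counting: a countable structure with a decidable monadic theory is interpretable in a coloured tree. The proof rests on a dichotomy for classes of finite structures. Either a monadic transduction produces all finite graphs from the class, or fixed formulas define in each structure a tree from which the structure can be recovered. It also follows that the monadic transduction hierarchy of finite structures is a chain of type $\omega+3$.
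\end{abstract}

Which structures have a decidable monadic second-order (MSO) theory? The classical examples come from trees. Countable ordinals, the graphs of the pushdown hierarchy \cite{caucal} and Braud's covering graphs of ordinals \cite{braud} can all be interpreted in colourings of the infinite binary tree. Braud closes his paper by asking for operations, beyond interpretation and treegraph, that would produce further decidable theories. Seese's conjecture \cite{seese} predicts the limit of any such programme: decidability should always imply interpretability in a tree. For arbitrary signatures, this interpretability is measured by Blumensath's partition width \cite{blumensath,bcl}.

The main published results concern graphs. Seese treated planar graphs, and the logic that also quantifies over sets of edges. Courcelle and Oum \cite{courcelleoum} proved the conjecture for graphs under the stronger hypothesis that the theory stays decidable with a parity predicate. Dawar and Sankaran \cite{dawar} dealt with several hereditary classes without parity. A related line of work defines tree decompositions by formulas when the width is already known to be bounded: for tree-width \cite{bp}, linear clique-width \cite{bgp} and recently clique-width \cite{siebertz}. The last paper still lists the conjecture as open. The argument of Courcelle and Oum uses vertex-minors, and does not apply to relations of higher arity.

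This paper proves the conjecture for all finite relational signatures. The main result is Theorem~\ref{main}: if a class of finite structures does not transduce all graphs, then each of its members carries an MSO-definable tree on its own domain, in which its relations are again MSO-definable. Such a tree plays the part that a covering graph plays for an ordinal. It is a sparse skeleton with no loss of information.

Section~\ref{matrices} treats binary relations, which are the base of an induction on the arity. Section~\ref{arity} contains the induction. It shows, in an ultraproduct, that every dependence between indiscernible sequences is already visible in some definable tree. Section~\ref{theories} draws the consequences for decidable theories and for the transduction hierarchy. The longer proofs are in the appendix.

Several ideas are borrowed. Lemma~\ref{laminar} is due to Campbell and K\"ohler \cite{ck}. Section~\ref{matrices} adapts the delayed decompositions of Bourneuf and Thomass\'e \cite{bt}, the bimodular decomposition of bipartite graphs \cite{fouquet}, and the iterated breadth-first search of Klein, Plotkin and Rao \cite{kpr}. Section~\ref{arity} relies on the theory of monadic NIP of Baldwin and Shelah \cite{bs,shelah} and of Braunfeld and Laskowski \cite{bl}.

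\section{Definitions}

\subsection{Structures}

Signatures are finite and relational, and structures are finite unless stated otherwise. The domain is written $V$. MSO has no counting predicate. A \emph{transduction} takes a fixed number of copies of a structure, colours them arbitrarily with a fixed number of unary predicates, and applies an MSO interpretation. Transductions compose, and sentences can be translated backwards through them \cite{ce}. A class is \emph{dependent} if no transduction produces all finite graphs from it.

Fix a class. A relation or a family of sets, given in each member, is \emph{definable} if one MSO formula defines it in all members. The formula may use a fixed number of set parameters, chosen separately in each member. Parameters can select one of finitely many formulas, so a bound on the size of the formula is enough. The word \emph{bounded} means bounded independently of the member.

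\subsection{Trees}

A \emph{tree} on $V$ is rooted, unordered and coloured: it consists of a parent function and finitely many unary predicates. We write $V_s$ for the subtree at $s$, and $x\wedge y$ for the \emph{meet} of $x$ and $y$, their lowest common ancestor. A relation is \emph{arboreal} if it is MSO-definable in a definable tree, using only the parent function and the colours. A class is arboreal if one definable tree does this for all its basic relations.

We use two standard forms of the composition method \cite{ce}. They concern a fixed MSO formula on trees, and \emph{type} means the MSO theory up to a quantifier rank depending on this formula.
\begin{description}
\item[(C1)] If $\bar x$ lies in $V_s$ and $\bar y$ outside, the truth value at $(\bar x,\bar y)$ depends only on the type of $\bar x$ in $V_s$ and on the type of $\bar y$ in the rest of the tree, with the parent of $s$ marked.
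\item[(C2)] Let $s\neq s'$ be siblings, let $x\in V_s$ and $x'\in V_{s'}$ have the same type in these subtrees, and let $\bar y$ avoid both. Then the truth values at $(x,\bar y)$ and $(x',\bar y)$ agree.
\end{description}

\begin{lemm}\label{choice}
An arboreal binary relation contains a definable function with the same domain.
\end{lemm}

\begin{proof}
At each node, mark two children for each type of subtree, or one if there is only one, and order the marked children by colours. Suppose that $v$ is related to $w$. By (C2), we can replace an unmarked child on the path from $v\wedge w$ down to $w$ by a marked one that is not above $v$. Doing so from the top, we obtain a $w$ for which this path uses only marked children. Such elements are definably ordered, first by $v\wedge w$ and then lexicographically. Take the least.
\qed\end{proof}

\subsection{Two definability tools}

A \emph{laminar family} is a family of nonempty subsets of $V$, any two of which are nested or disjoint. We always include $V$ and the singletons, and view the family as a tree.

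\begin{lemm}[\cite{ck}]\label{laminar}
For a definable laminar family, there is a definable injection sending each non-singleton member to one of its elements.
\end{lemm}

Distances in a graph cannot in general be compared in MSO. They can when the graph is dense enough.

\begin{lemm}\label{distance}
Consider digraphs in which every vertex is equal or adjacent, in some direction, to an end of every arc. One formula, with a set $F$ as its only parameter, compares the distances from $F$ of the vertices reachable from $F$.
\end{lemm}

\section{Matrices}\label{matrices}

In this section we encode a binary relation by unary functions. We search the relation in a breadth-first manner and recurse into the layers. If the recursion goes on for too long, the successive searches form a grid.

\subsection{Tame classes}

A \emph{matrix} $M$ has a set $V$ of vertices, divided into rows and columns, and a value $M(v,w)=M(w,v)\in\{0,1\}$ whenever $v$ and $w$ are on opposite sides. An \emph{entry} is a pair made of a row and a column. Subsets of $V$ are identified with submatrices. A vertex $v$ \emph{splits} a set $Z$ if $M(v,\cdot)$ is not constant on $Z$. A \emph{module} is a set split by no vertex outside it. \emph{Twins} are two vertices on the same side with the same values.

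A class of matrices is \emph{tame} if its members have a bounded number of definable functions $V\to V$, such that the matrix is definable from these functions alone. Functions on a bounded number of copies of $V$ are allowed, since they amount to functions on $V$ and colours. An \emph{ideal} is a tame class that is \emph{hereditary}, i.e. closed under submatrices. We tacitly add the matrices without entries to every ideal.

Tameness is preserved by finite unions and by adding twins. The matrices whose entries are covered by a bounded number of members of an ideal form an ideal. Matrices of bounded size form an ideal, and so do those whose rows, or whose columns, are all constant. The same holds for matrices without a $2\times2$ identity submatrix. Indeed, once twins are removed, these have a definable linear order in which $M(u,a)=1$ iff the row $u$ precedes the column $a$, and its successor function suffices.

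A laminar family has \emph{delay} $c$ if every vertex that splits a member belongs to the $c$-th ancestor of this member, taken to be $V$ if there is none. The \emph{cells} of a member $A$ are the members $c+1$ levels below $A$, together with the singletons below $A$ that are reached earlier. A \emph{sample} of $A$ consists of one row from each cell that has a row, and one column from each cell that has a column.

\begin{lemm}\label{gluing}
Let the matrices of a class carry a definable laminar family of fixed delay $c$. The class is tame in both of the following cases.
\begin{enumerate}
\item All samples belong to one tame class.
\item We have $c=0$, and there is a tame class containing, for each non-singleton member, a subset that includes a sample and has at most four vertices in each cell.
\end{enumerate}
\end{lemm}

A function $\tau:V\to\{0,1\}$ defines a digraph, with an arc $v\to w$ when $v,w$ are opposite and $M(v,w)\neq\tau(v)$. We write $\Out(B)$ for the set of out-neighbours of $B$. The letter $\theta$ denotes one of the four functions that are constant on each side. It is \emph{flat} if it is constant, and \emph{steep} otherwise. For steep $\theta$, opposite vertices are joined by exactly one arc, so Lemma~\ref{distance} applies.

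A matrix is the \emph{$\theta$-sum} of a partition $Z_1,\dots,Z_m$ if no $\theta$-arc leads from $Z_i$ to $Z_j$ for $i<j$. The strong components of the $\theta$-digraph give the finest such partition.

\begin{lemm}\label{sums}
The $\theta$-sums of members of an ideal form an ideal.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{gluing} to the strong components, with delay $0$. A component belongs to the ideal. If $\theta$ is flat, a sample of $V$ differs from a constant matrix only on a matching. If $\theta$ is steep, it has no $2\times2$ identity.
\qed\end{proof}

\subsection{Frames}

A \emph{frame} for $Q\subseteq V$ is a set $B$ disjoint from $Q$, with a function $\tau:B\to\{0,1\}$, such that no arc leads from $B$ into $Q$, and all of $B$ is reachable inside $B$ from one vertex, its root.

Let $\K$ be a hereditary class and $\I$ an ideal. A matrix $Q$ belongs to $\K[\I]$ if it is a submatrix of a member of $\K$, in which it has a frame $B$ with the following property: every subset of $Q$ that is split by no vertex of $\Out(B)$ belongs to $\I$. The class $\K[\I]$ is hereditary.

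\begin{prop}\label{key}
If $\K[\I]$ is tame for every ideal $\I$, then $\K$ is tame.
\end{prop}

Before turning to its proof, we show how this proposition is used.

\begin{prop}\label{tame}
Every hereditary dependent class of matrices is tame.
\end{prop}

\begin{proof}
Let $\K_0$ be hereditary and not tame. Proposition~\ref{key} gives ideals $\I_t$ such that no class $\K_t=\K_{t-1}[\I_t]$ is tame. Fix $j$. Each $Q\in\K_{2j}$ ends a sequence $Q_0\supseteq\dots\supseteq Q_{2j}=Q$ with $Q_0\in\K_0$, where $Q_t$ has a frame $B_t$ in $Q_{t-1}$ as in the definition. Let $r_t$ be its root, and let $Y_t=\Out(B_t)\setminus B_t$, computed in $Q_{t-1}$. Two vertices of $Q$ on the same side are \emph{$t$-equivalent} if they agree on $Y_t$. The union of a class of rows and a class of columns belongs to $\I_t$.

As $\K_{2j}$ is not tame, its members cannot all be covered by boundedly many members of $\I_1\cup\dots\cup\I_{2j}$. In a suitable $Q$ we can therefore choose an arbitrarily long sequence of entries such that, for every $t$, each entry has a row or a column that is $t$-equivalent to no earlier one. By the pigeonhole principle there are arbitrarily many vertices on one side, say rows, that are pairwise $t$-inequivalent for $j$ values of $t$. Keep these values only.

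The frames are disjoint, so their functions combine into one function on $B=\bigcup B_t$. For $y\in Y_t$, let $\rho(y)$ be the set of roots from which $y$ can be reached by a path whose other vertices are in $B$. It contains $r_t$. It contains no $r_s$ with $s<t$, because no arc leads from the frames up to $B_s$ into $Q_s$, which contains $y$ and the later frames. Thus $\rho(y)$ determines $t$.

For each $t$ and each pair of our rows, choose a column of $Y_t$ that separates them. By Ramsey's theorem we may assume that $\rho$ is constant on the columns chosen for $t$. The partition of the chosen columns according to $t$ is then defined by a formula independent of $j$.

A matrix with sufficiently many distinct rows contains, up to permutations, an $n\times n$ identity, complement of the identity, or triangular matrix \cite{ding}. Applying this $j$ times, we keep $n$ rows, and $n$ columns for each $t$, forming matrices of these kinds. Their diagonals are first-order definable. We obtain a $j\times n$ array of vertices in which both coordinates are definable equivalences. Marking a subset of the array yields any bipartite graph, so $\K_0$ is not dependent.
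\qed\end{proof}

\subsection{Zones}\label{zones}

We now assume the hypothesis of Proposition~\ref{key}. Fix $M\in\K$ without twins, and a vertex $r$. An entry $e=(u,a)$ not containing $r$ defines a function $\tau_e$, equal to $M(\cdot,a)$ on rows and to $M(u,\cdot)$ on columns. Arcs are those of $\tau_e$ unless stated otherwise. No arc enters $u$ or $a$.

We would like to use the breadth-first search from $r$, but its layers need not be definable. We therefore cross in a single step any stretch on which $\tau_e$ agrees with some $\theta$.

Let $S\subseteq V$ and $F=\Out(S)\setminus S$. For each $\theta$, call $v$ \emph{wrong} if $\tau_e(v)\neq\theta(v)$. Let $\Lambda^\theta_0$ be the set of vertices of $F$ that are not wrong. Let $\Lambda^\theta_d$ be the set of vertices at distance $d$ from $\Lambda^\theta_0$ in the $\theta$-digraph of $V\setminus S$, and let $\delta\leq\infty$ be the first $d$ such that $\Lambda^\theta_d$ contains a wrong vertex.
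\begin{itemize}
\item If $\theta$ is steep, $K_\theta$ is the union of the finite-distance layers $\Lambda^\theta_d$ with $d\leq\delta$.
\item If $\theta$ is flat, call $v$ \emph{quiet} if $\Out(v)\setminus S$ has no wrong vertex. Then $K_\theta$ is the least set that contains $\Lambda^\theta_0$, and contains $\Out(v)\setminus S$ for each of its quiet vertices $v$.
\end{itemize}
With $K=\bigcup_\theta K_\theta$, put $S^+=S\cup K\cup\Out(K)$. Note that $F\subseteq K$. Finally, put
\[
S_0(e)=\{r\},\qquad S_{i+1}(e)=S_i(e)^+,\qquad Z_i(e)=V\setminus\bigl(S_i(e)\cup\Out(S_i(e))\bigr).
\]
The \emph{zones} are $V$ and the sets $Z_i(e)$. The set $S_i(e)$ is a frame for $Z_i(e)$.

\begin{lemm}\label{zonetree}
The zones form a definable family. Two zones that share an entry are nested, so the zones form a tree. A vertex that splits a zone belongs to its parent. The minimal zones other than $V$ are modules avoiding $r$.
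\end{lemm}

The hypothesis on $\K$ serves to cross one level of this tree.

\begin{lemm}\label{step}
For every ideal $\I$ there is an ideal $\I'$ with the following property. If $Q$ is included in a non-minimal zone $Z$, and $Q\cap Z'\in\I$ for every child $Z'$ of $Z$, then $Q\in\I'$.
\end{lemm}

Incomparable zones may share rows, or share columns. The next lemma limits this. Write $X\Subset X'$ if $X'$ contains $X$ and every vertex that splits $X$.

\begin{lemm}\label{contact}
In a matrix without twins, let $X\Subset X'\Subset X''$ and $Y\Subset Y'$. Suppose that $u\in X\cap Y$ splits $X$, and that $Y$ has another vertex on the side of $u$. Then $X''\cap Y'$ contains an entry.
\end{lemm}

\begin{proof}
Say that $u$ is a row, that it separates $a,a'\in X$, and that $u'\in Y$ is another row. If $u$ and $u'$ differ on $a$ or $a'$, this column belongs to $X\cap Y'$. Otherwise $u'$ splits $X$, so $u'\in X'$. A column separating $u$ from $u'$ then belongs to $X''\cap Y'$.
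\qed\end{proof}

\begin{lemm}\label{rooted}
Let $\I$ be an ideal. The matrices of $\K$ without twins, having a vertex $r$ such that all modules avoiding $r$ are in $\I$, form a tame class.
\end{lemm}

\begin{proof}
A vertex is \emph{active} in a zone if it belongs to the zone and splits it, and the zone has at least two rows and two columns. It is then active in all ancestors. Let $\Own(Z)$ be the set of vertices active in some grandchild of $Z$, except that $\Own(V)=V$. These sets increase with $Z$. By Lemma~\ref{contact}, they are disjoint for incomparable zones. The nonempty ones thus give a definable laminar family $\Lam$.

A vertex that splits $\Own(Z)$ splits $Z$, so it is active in the parent of $Z$ and owned by the third ancestor of $Z$. Hence $\Lam$ has delay $3$.

We show by induction on $k$ that one ideal contains all sets $Q\subseteq X\in\Lam$ having at most one row and one column in each member $k$ levels below $X$. This is clear if $k=0$ or $X$ is a singleton. Otherwise let $Z$ be the smallest zone with $\Own(Z)=X$. By three applications of Lemma~\ref{step}, it suffices to treat $Q\cap Z''$, where the zone $Z''$ is minimal or three levels below $Z$.

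The minimal case is covered by the hypothesis, and a zone with only one row or one column is trivial. In the remaining case, the active vertices of $Z''$ are owned by a child of $Z$, so they lie in one child of $X$. The induction hypothesis applies to their intersection with $Q$. The other vertices of $Z''$ are constant on $Z''$. So $Q\cap Z''$ is covered by three members of an ideal.

The case $k=4$ includes all samples, and Lemma~\ref{gluing} concludes.
\qed\end{proof}

Proposition~\ref{key} follows from Lemma~\ref{rooted} by a modular decomposition, given in the appendix.

\subsection{From functions to trees}

\begin{theo}\label{binary}
In a dependent class, any finitely many definable binary relations are definable in one definable tree.
\end{theo}

\begin{proof}
View each relation as a matrix on two copies of $V$. By Proposition~\ref{tame}, the relations are definable from finitely many definable functions. Let $G$ be the graph with edges $\{v,f(v)\}$ for these functions $f$. Its edges can be represented in copies of $V$, so its minors are obtained by a transduction. Grids transduce all graphs. By the grid minor theorem \cite{rs}, $G$ has bounded tree-width. By the theorem of Boja\'nczyk and Pilipczuk \cite{bp}, an MSO transduction then produces a rooted tree decomposition of $G$ of bounded width.

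Colour the vertices so that the colours in each bag are distinct. Put $u$ above $v$ if the highest bag containing $u$ is strictly above that of $v$, or if these bags are equal and $u$ has the smaller colour. This is a definable forest on $V$. If $u$ and $v$ are adjacent, one of them, say $u$, is above the other, and it is the lowest vertex of its colour above $v$. So finitely many further colours record all the functions. Attach the other roots to one root, and mark them.
\qed\end{proof}

\section{Higher arities}\label{arity}

By Theorem~\ref{binary}, each binary slice of a relation has a tree. The difficulty is to find one tree that serves all slices at once.

\subsection{The limit structure}

Fix a sequence $(\mathfrak A_i)$ of structures from a dependent class, and a nonprincipal ultrafilter. In this section, statements about the $\mathfrak A_i$ are meant for almost all $i$. Expand these structures by a symbol for every definable relation, with every choice of set parameters. Let $\MM$ be a large saturated elementary extension of their ultraproduct. Formulas, types and indiscernibility now refer to first-order logic in this expanded language.

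A definable tree $T'$ \emph{refines} $T$ if $T$ is MSO-definable in $T'$. By Theorem~\ref{binary}, refinement is directed and all definable binary relations are arboreal. Arboreal relations are closed under first-order definitions. By repeated use of Lemma~\ref{choice}, every formula $\psi(v,\bar w)$ with a single input variable $v$ has definable Skolem functions.

The expanded structures do not transduce all graphs in first-order logic, so the theory of $\MM$ is monadically NIP \cite{bs,shelah}. We use the following consequences. Over a small model $N\preceq\MM$, write $B\perp A$ if the type of $B$ over $N\cup A$ is finitely satisfiable in $N$.

\begin{prop}[\cite{shelah}; \cite{bl} and its corrigendum]\label{nip}
\begin{enumerate}
\item Given two mutually indiscernible sequences and a single element $c$, one of the sequences is indiscernible over $c$.
\item A sequence without endpoints that is indiscernible over each element of a set $B$ is indiscernible over $B$.
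\item If $B\perp A$ and $c$ is a single element, then $Bc\perp A$ or $B\perp Ac$.
\end{enumerate}
\end{prop}

Sequences are indexed by $\mathbb Q$ unless stated otherwise. Let $(\bar a_l,\bar b_l)$ be an indiscernible sequence of finite tuples. Its two parts are \emph{independent} if $(\bar a_l)$ is indiscernible over the set of all $\bar b_l$. This is symmetric. Indeed, it says that a formula can always be evaluated after moving the indices of the $\bar a_l$ before those of the $\bar b_l$. Applying Proposition~\ref{nip}(2) on each side in turn, we see that two parts are independent as soon as all their pairs of coordinates are.

We say \emph{tree-indiscernible} and \emph{tree-independent} when only arboreal relations are considered. Our aim is to show that the two notions of independence coincide.

\subsection{Stars}

Consider an indiscernible sequence $(x_l)$ of distinct elements and a definable tree. Either all meets $x_l\wedge x_m$ with $l\neq m$ are equal, or the sequence is a \emph{comb}. This means that, after possibly reversing the indices, the node $u_l=x_l\wedge x_m$ does not depend on $m>l$, and descends strictly as $l$ increases. By (C2), a comb in $T$ is a comb in every refinement of $T$. The sequence is a \emph{star} if it is a comb in no definable tree.

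\begin{lemm}\label{star}
If a star is tree-indiscernible over an element $b$, then it is indiscernible over $b$.
\end{lemm}

The proof is in the appendix, and its idea is as follows. The meets of the star generate a model over which all pairs of siblings of the relevant type look alike. A hidden order on these siblings must then be an approximate ultrametric. Lemma~\ref{distance} rounds this ultrametric to a binary relation, which some tree must see. So there is no hidden order. The type is then definable, and any dependence on $b$ can be expressed by a binary relation.

\subsection{Combs}

\begin{theo}\label{independence}
Tree-independent parts of an indiscernible sequence are independent.
\end{theo}

\begin{proof}
Otherwise two coordinates $X=(x_l)$ and $Y=(y_l)$ are tree-independent and not independent. By Lemma~\ref{star}, both are combs in all sufficiently fine trees. In such a tree, the subtrees at the meets of $X$ either all contain $Y$ or all avoid $Y$, and likewise with $X$ and $Y$ exchanged. Containment cannot hold in both directions. After exchanging the sequences or reversing the indices, we obtain a cofinal set $\mathcal T$ of trees in which $X$ descends as $l$ increases, and the subtrees at its meets avoid $Y$.

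Fix $T_1\in\mathcal T$, and keep only its refinements in $\mathcal T$. The notations $u_l$ and $V_s$ refer to $T_1$. For $T\in\mathcal T$, let $V^T_a$ be the subtree of $T$ at the $T$-meet of $x_a$ and a later term. By (C1), $(x_l)_{l>a}$ is indiscernible for the relations of $T_1$ over any element outside $V^T_a$, and $(x_l)_{l<a}$ is so over any element inside. Hence, for $b<m$,
\begin{equation}\label{parallel}
V_{u_b}\setminus V_{u_m}\ \text{ is included in $V^T_a$ for $a<b$, and is disjoint from $V^T_a$ for $a>m$.}
\end{equation}

\emph{Locating the dependence.} The sequence $Y$ is not indiscernible over $x_l$. So some formula $\phi(x_l,\cdot)$ separates two increasing tuples $\bar y_l,\bar y'_l$ from $Y$. We take their indices in an open interval $J_l$ around $l$. We then keep a dense family of indices $l$ with disjoint intervals, so that $(x_l,\bar y_l,\bar y'_l)$ is indiscernible. Let $D_l$ be the set of elements $c$ such that $\phi(c,\cdot)$ separates $\bar y_l$ from $\bar y'_l$.

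For $a<b<l$, the set $D_l$ avoids $V_{u_a}\setminus V_{u_b}$. Indeed, the part of $X$ before $J_l$ and the part of $Y$ inside $J_l$ are mutually indiscernible, and neither would be indiscernible over an element of the intersection. Therefore the meet $v_l$ of $D_l\cap V_{u_a}$ does not depend on $a<l$. It is an ancestor of $x_l$, and it lies in $V_{u_b}$ for all $b<l$. The $v_l$ are thus distinct, and $I=(x_l,v_l)$ is indiscernible.

\emph{Choosing distant witnesses.} Let $T\in\mathcal T$, and let $s$ be a $T_1$-ancestor of a node $v$. A pair of tuples \emph{aims at $v$ from $s$} if
\begin{itemize}
\item $v$ is the $T_1$-meet of the elements $c\in V_s$ such that $\phi(c,\cdot)$ separates the two tuples, and
\item the tuples avoid the smallest subtree of $T$ containing the $T_1$-path from $s$ to $v$.
\end{itemize}
Let $g_T$ be a definable function choosing for each $v$, if possible, a pair that aims at $v$ from the highest possible $s$. Put $W_T=(g_T(v_l))_l$.

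By (\ref{parallel}), $(\bar y_l,\bar y'_l)$ aims at $v_l$ from every $u_b$ with $b<l$. So $g_T(v_l)$ aims at $v_l$ from at least that high. This has two consequences. First, $v_l$ is defined from $g_T(v_l)$ and $u_b$ by a formula that does not depend on $T$. Second, by (\ref{parallel}) again, $W_T$ avoids every $V^T_a$. By (C1), $I$ is then indiscernible over $W_T$ for the relations definable in $T$.

\emph{Passing to the limit.} Take an ultrafilter on $\mathcal T$ containing all final segments. Choose $W^0,W^1,\dots$ in turn, so that the type of $W^r$ over $I$ and the earlier terms is the limit of the types of the $W_T$. Then:
\begin{itemize}
\item $(W^r)_{r<\omega}$ is indiscernible over $I$;
\item $(x_l,v_l,W^0_l,W^1_l,\dots)_l$ is indiscernible;
\item $I$ and $W^0$ are tree-independent, but not independent.
\end{itemize}
Each $W_T$ is the image of $I$ under a definable function, so it is tree-indiscernible over $W^0$. The same therefore holds for $W^1$.

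Choose a coordinate $(c^0_l)$ of $W^0$ that is not independent of $I$, and let $(c^r_l)$ be the same coordinate of $W^r$. By Lemma~\ref{star}, it is a comb in some tree $T_2$. Fix indices $a<a'<l<b<b'$, and put $C^r=(c^r_a,c^r_{a'},c^r_b,c^r_{b'})$. In $T_2$, the element $c^0_l$ lies below exactly one of $c^r_a\wedge c^r_{a'}$ and $c^r_b\wedge c^r_{b'}$ when $r=0$. This fails for $r=1$, by tree-indiscernibility. So $(C^r)_r$ is not indiscernible over $c^0_l$. Neither is the restriction of $I$ to the interval $(a',b)$. These two sequences are mutually indiscernible, which contradicts Proposition~\ref{nip}(1).
\qed\end{proof}

\subsection{Lowering the arity}

Let $R$ be a definable $n$-ary relation and $T$ a definable tree. Let $x\in V_s$ and $x'\in V_{s'}$, where $s$ and $s'$ are children of $t$, possibly equal. We call $x$ and $x'$ \emph{exchangeable at $t$} if replacing $x$ by $x'$, in any one position of a tuple whose other coordinates avoid $V_s\cup V_{s'}$, does not change the value of $R$.

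\begin{lemm}\label{good}
There are a definable tree and an integer $k$ such that no node $t$ has $k$ proper descendants that are pairwise not exchangeable at $t$.
\end{lemm}

\begin{proof}
Suppose not, and fix $T$. In $\MM$, some node $t$ has infinitely many such descendants $x_1,x_2,\dots$ By Ramsey's theorem we may assume that they lie below one child $s$, or below distinct children, and that one position of $R$ witnesses all the failures. Write $R(x,\bar y)$ with $x$ in this position, and let $\bar y_{jk}$ be a witness for $x_j,x_k$. By Ramsey's theorem again, we may assume that $R(x_m,\bar y_{jk})$ does not depend on $m>k$. We may also assume that $\bar y_{jk}$ avoids the subtrees of all the children concerned, since it can meet only $n$ of them.

From the triples $(x_{2l},x_{2l+1},\bar y_{2l,2l+1})$, extract a sequence $(x_l,x'_l,\bar y_l)$ that is indiscernible over $t$, and over $s$ in the first case. It satisfies $R(x_m,\bar y_l)\leftrightarrow R(x'_m,\bar y_l)$ for $l<m$, but not for $l=m$. So its parts $(x_l,x'_l)$ and $(\bar y_l)$ are not independent. By (C1) or (C2), they are independent for the relations definable in $T$. One position of $R$ serves for a cofinal set of trees. Compactness gives such a sequence with tree-independent parts, contradicting Theorem~\ref{independence}.
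\qed\end{proof}

\begin{lemm}\label{all}
Every definable relation is arboreal.
\end{lemm}

\begin{proof}
We use induction on the arity $n$. Theorem~\ref{binary} covers $n\leq2$. Let $R$ have arity $n\geq3$, and take a tree from Lemma~\ref{good}.

For each node $t$, choose a maximal set of pairwise non-exchangeable proper descendants. Do this $n$ times, each time discarding the children used before. For each child that was used, add a maximal such set inside its subtree. We get a bounded number of \emph{representatives} of $t$. Every proper descendant of $t$ is exchangeable with a representative below the same child, or with $n$ representatives below distinct children. By Skolem functions, the representatives can be listed by definable functions $f_1,\dots,f_h$. Let $f_0$ be the identity.

Given $(x_1,\dots,x_n)$, take a lowest node $t$ whose subtree contains two of the coordinates, say $x_1$ and $x_2$. Each of these is $t$ itself, or is the only coordinate below its child of $t$. If $x_1\neq t$, exchange it with a representative whose child has no other coordinate below it. Then do the same with $x_2$. This gives
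\[
R(x_1,\dots,x_n)\iff R(f_\alpha(t),f_\beta(t),x_3,\dots,x_n).
\]
For fixed $\alpha$ and $\beta$, the right-hand side is a relation of arity $n-1$, hence arboreal. The valid choices of $t,\alpha,\beta$ and of the two positions are described by the tree, the functions $f_\alpha$, and the binary relations ``$x$ is exchangeable with $f_\alpha(t)$ at $t$''. So $R$ is first-order definable from arboreal relations.
\qed\end{proof}

We can now prove the dichotomy.

\begin{theo}\label{main}
A class of finite structures over a finite relational signature is dependent if and only if it is arboreal.
\end{theo}

\begin{proof}
Graphs transduced from trees have bounded clique-width \cite{ce}, so arboreal classes are dependent. Suppose that a dependent class is not arboreal. For each $i$, choose a member $\mathfrak A_i$ for which formulas of size at most $i$ cannot define a tree and recover the structure from it. By Lemma~\ref{all} and directedness, fixed formulas do so for infinitely many $i$, a contradiction.
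\qed\end{proof}

\section{Decidable theories}\label{theories}

We now obtain Seese's conjecture.

\begin{theo}\label{seese}
Fix a finite relational signature.
\begin{enumerate}
\item A class of finite structures with a decidable MSO theory is MSO-interpretable in a class of finite coloured trees with a decidable MSO theory.
\item A countable structure with a decidable MSO theory is MSO-interpretable in a colouring of the infinite binary tree.
\end{enumerate}
\end{theo}

\begin{proof}
In both cases, the class of finite substructures is dependent. Otherwise a transduction would produce all finite linearly ordered graphs from the given class or structure. Finiteness of a linear order is expressible in MSO. Backward translation would then decide whether a first-order sentence holds in some finite graph, contradicting Trakhtenbrot's theorem. So Theorem~\ref{main} applies.

For (1), take all the trees given by those choices of parameters for which the structure is correctly recovered. This condition is expressible in MSO, so backward translation decides the theory of these trees.

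For (2), we use two results of Blumensath \cite{blumensath}. Finite structures interpreted in trees by fixed formulas have bounded partition width. A countable structure whose finite substructures have bounded partition width is interpretable in a colouring of the infinite binary tree.
\qed\end{proof}

Thus no extension of the pushdown hierarchy, whatever its operations and its arities, can keep monadic theories decidable and leave the structures interpretable in coloured trees.

Blumensath and Courcelle \cite{bc} compare classes of finite structures by transductions. They determine the resulting hierarchy for incidence structures, and leave the general case open.

\begin{corr}
Every class of finite relational structures is equivalent, under MSO transductions, to one of the following: the trees of height at most $n$ for some $n$, the paths, the trees, or the grids. The hierarchy is a chain of type $\omega+3$.
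\end{corr}

\begin{proof}
A class that is not dependent is equivalent to the grids. By Theorem~\ref{main}, any other class is equivalent to a class of coloured trees, and hence to the class of their incidence structures. The classification of \cite{bc} applies to these.
\qed\end{proof}

\section{Perspectives}

We have shown that a class of finite structures either encodes all graphs or is, up to MSO definitions in both directions, a class of trees. The proof is not effective. It would be interesting to bound the size of the formulas in Theorem~\ref{main} in terms of the graphs that the class fails to transduce.

In Theorem~\ref{seese}(2), the colouring cannot always have a decidable theory. Every countable ordinal has a decidable theory, whereas only countably many colourings do. One may still ask whether every decidable monadic theory of a countable structure has a model interpretable in a tree with a decidable theory. For ordinals this is true, since every countable ordinal has the same monadic theory as one in the pushdown hierarchy \cite{braud}.

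\appendix

\section{Proofs}

\subsection{Proof of Lemma \ref{laminar}}

We include a proof for completeness. Call a member even or odd according to its depth. This is definable: guess a set that contains every other difference between consecutive ancestors.

Given $P\subseteq V$, give a singleton the value $1$ if it is included in $P$. Give a non-singleton member the disjunction of the values of its children if it is even, and their conjunction if it is odd. A member $X$ has value $1$ iff there is a nonempty $W\subseteq P\cap X$ such that, whenever an odd member included in $X$ meets $W$, all its children meet $W$. So values are definable from $P$.

Suppose that one child of each non-singleton member is prescribed. We assign pairs of values from the top, starting with $11$ for $V$, by the following table.
\[
\begin{array}{l|ccc}
\text{parent}&\ \text{prescribed child}\ &\ \text{one other child}\ &\ \text{remaining children}\\ \hline
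\text{even, }11&10&01&00\\
\text{even, }10\text{ or }01\ &\text{as the parent}&00&00\\
\text{odd, }00&10&01&11\\
\text{odd, }10\text{ or }01&\text{as the parent}&11&11
\end{array}
\]
The pairs on the singletons define two sets, which produce exactly these values. The prescribed child is the only child with pair $10$ or, if there is none, the only child with pair $01$.

With four sets we can thus define a first child and a different second child of each non-singleton member $X$. Send $X$ to the element reached from its second child by following first children. This map is injective.
\qed

\subsection{Proof of Lemma \ref{distance}}

Let $p_0\to\dots\to p_m$ be a shortest path from $F$ to a farthest reachable vertex. Its order is definable from its vertex set and $p_0$: $x$ precedes $y$ iff every path from $p_0$ to $y$ inside this set passes through $x$.

Let $v$ be at distance $d$, and let $i$ be least such that $p_i\to v$, with $i=m$ if there is none. Then $i\geq d-1$. If $d+3\leq m$, then $v$ is adjacent to $p_{d+2}$ or $p_{d+3}$, and this arc must be directed towards $v$. So $i\leq d+3$ in all cases. Hence $i$ and the residue of $d$ modulo $5$ determine $d$.

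The preorder of distances is therefore definable with parameters. To remove them, quantify them existentially and check that the first class is $F$, that each further class consists of the new out-neighbours of the previous one, and that the last class has none.
\qed

\subsection{Proof of Lemma \ref{gluing}}

By Lemma~\ref{laminar}, the members of the family can be represented in two copies of $V$. The same lemma, applied to the traces on rows and on columns, chooses definably a row and a column in each member that has some. This gives a definable sample of each member $A$. A member is a cell of at most $c+1$ others, so the disjoint union of these samples fits in a bounded number of copies of $V$.

In the second case we use the given subsets in place of the samples. The values inside a cell are stored in its colours, and the values between two cells do not depend on the vertices chosen. So this disjoint union is definable as well.

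Define the functions witnessing tameness in all these matrices at once, by relativising their formulas. Add the parent function of the laminar family, and the functions sending each vertex of the disjoint union to its cell and to its member $A$.

To recover $M(u,a)$, let $A$ be the least member containing $u$ and $a$. They lie in different children of $A$. The cell of $u$ is a singleton, or its $c$-th ancestor is the child containing $u$. In either case no vertex of the other child splits it. The same holds for the cell of $a$. So $M(u,a)$ is the value between these two cells in the matrix attached to $A$.
\qed

\subsection{Proof of Lemma \ref{zonetree}}

The set $S^+$ is determined by $S$ and the restriction of $\tau_e$ to $S^+$. If an entry $e'$ lies in $Z_i(e)$, then $\tau_{e'}$ and $\tau_e$ agree on $S_i(e)$. Hence $S_j(e')=S_j(e)$ and $Z_j(e')=Z_j(e)$ for $j\leq i$, and zones that share an entry are nested. If $Z_i(e)=Z_{i+1}(e)$, then $S_{i+1}(e)$ is closed under arcs. The sequence is constant from there on, and this zone is a module avoiding $r$. A vertex outside $Z_i(e)$ belongs to $S_{i+1}(e)$, so it does not split $Z_{i+1}(e)$.

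It remains to define the sets $S_i(e)$ from $e$ and $r$. We omit $e$. The operation $S\mapsto S^+$ is definable, using Lemma~\ref{distance} for steep $\theta$. Let $S_m$ be the first stable term, and let $\ell(v)$ be the least $i$ such that $v\in S_i$. It suffices to define the preorder given by $\ell$ on $S_m$ with a bounded number of parameters, which may depend on $e$. We can then quantify these parameters and check that the successive initial segments are $\{r\},\{r\}^+,\dots$ up to a fixed point.

An arc increases $\ell$ by at most one. So for opposite $v,w\in S_m$,
\begin{equation}\label{default}
\ell(w)\geq\ell(v)+2\quad\Longrightarrow\quad M(v,w)=\tau(v).
\end{equation}
Every vertex is reached from $r$ by a path on which $\ell$ does not decrease. Let $P$ be a shortest such path ending at level $m$. No arc skips forward along $P$, so its order is definable. With $\ell$ modulo $5$ as parameters, the first vertex $p_i$ of $P$ at level $i$ can serve as a name for the number $i$.

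\emph{Markers.} Let $0<i<m$, and consider the construction of $S_i$ from $S=S_{i-1}$. The successor $p'_i$ of $p_i$ on $P$ has level $i$. Let $\theta$ agree with $\tau$ on $p_i$ and $p'_i$. Then $p_i\in K_\theta$, and $P$ later leaves $K_\theta$. We find an arc $z_i\to y_i$ at level $i$ such that $y_i$ is wrong and $z_i$ is not.
\begin{itemize}
\item If $\theta$ is flat, let $z_i$ be the vertex at which $P$ first leaves $K_\theta$. It is not quiet, which gives $y_i$.
\item If $\theta$ is steep, then $\delta$ is finite. Take a wrong $y_i\in\Lambda^\theta_\delta$ and a predecessor $z_i\in\Lambda^\theta_{\delta-1}$.
\end{itemize}
Let $x_i$ be the one of $p_i,p'_i$ that is on the side of $y_i$. Then $\tau(x_i)\neq\tau(y_i)$.

Sort the indices into boundedly many classes according to their parity, to $\theta$, to the side of $z_i$, and to whether $x_i\to z_i$. For each class, mark the vertices $p_i$, $x_i$, $z_i$ and $y_i$. The map $i\mapsto x_i$ is definable, since $x_i$ is on $P$. So is $i\mapsto z_i$ in a flat class. In a steep class, (\ref{default}) shows for $i\neq j$ that $x_i\to z_j$ iff $i>j$, and this identifies the index of $z_j$. In every class, $j$ is the least index $i$ such that $z_i\to y_j$. So $i\mapsto(x_i,y_i)$ is definable.

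\emph{Levels.} Let $N_i$ be the set of vertices of $S_m$ opposite to $x_i$ that do not split $\{x_i,y_i\}$. By (\ref{default}), it contains all vertices of that side with level at most $i-2$, and none with level at least $i+2$. Put $E_i=\{r\}\cup N_i\cup\Out(N_i)$ and $E_m=S_m$. Every vertex of $S_m\setminus\{r\}$ has an in-neighbour of at most its own level, so $S_{i-2}\subseteq E_i\subseteq S_{i+2}$. The least $i\geq1$ such that $v\in E_i$ thus differs from $\ell(v)$ by at most $2$. Together with $\ell(v)$ modulo $5$, it determines $\ell(v)$.
\qed

\subsection{Proof of Lemma \ref{step}}

If $Z=V$, it has at most two children, and they cover all entries not containing $r$. So let $Z=Z_i(e)$ and $S=S_i(e)$.

Say that $Q$ \emph{reduces} to a family of its subsets if, whenever these all lie in an ideal, $Q$ lies in an ideal depending only on that one. Sets without entries can be ignored. We have two reductions.
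\begin{enumerate}
\item If $B$ is a frame for $Q$, then $Q$ reduces to its subsets split by no vertex of $\Out(B)$. This is the hypothesis on $\K$. The set $B\cup\Out(B)$ is a frame for each such subset, with the function $\tau_{e'}$ of any of its entries $e'$.
\item Let $\Lambda_0,\Lambda_1,\dots$ be the distance layers from some set in the $\theta$-digraph of $V\setminus S$, and let $\Lambda_\infty$ be the unreachable part. Then $Q$ reduces to the sets $Q\cap(\Lambda_d\cup\Lambda_{d+1})$ and $Q\cap\Lambda_\infty$. To see this, sort rows and columns by $d$ modulo $3$, with $\infty$ as a fourth class. Each of the sixteen resulting submatrices is constant, or is a $\theta$-sum of subsets of the listed sets. Lemma~\ref{sums} applies.
\end{enumerate}
It suffices to reach subsets of children of $Z$ by a bounded number of reductions.

Apply (1) to $S$. All entries of the new $Q$ now give the same layers $\Lambda^\theta_d$. Apply (2) for each $\theta$, and let $d_\theta\geq1$ be the index of the first layer that meets the resulting $Q$. Let $B$ consist of $S$, $F$ and all finite-distance layers $\Lambda^\theta_d$ with $d\leq d_\theta-2$. No $\theta$-arc leads from these layers into $Q$, so their vertices are not wrong for any entry of $Q$. Hence $B$ is a frame for $Q$.

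Let $e'$ be an entry of $Q$. We claim that $S_{i+1}(e')$ is within six $\tau_{e'}$-arcs of $B$. If $d_\theta=\infty$, then $K_\theta\subseteq B$. Otherwise the vertices of $e'$ are in layers $d_\theta$ or $d_\theta+1$, and their predecessors on shortest paths are wrong. So $\delta\leq d_\theta$, and the layers up to $\delta$ are within two arcs of $B$. This handles steep $\theta$.

If $\theta$ is flat, take a wrong $y\in\Lambda^\theta_\delta$. A quiet vertex $v\in K_\theta$ opposite to $y$ has no arc to $y$. So $M(v,y)=\theta(v)=\theta(y)\neq\tau_{e'}(y)$, that is, $y\to v$. Every vertex of $K_\theta$ is reached from $F$ through quiet vertices. It is therefore within one arc of $F$ or three arcs of $y$, and so within five arcs of $B$. The claim follows.

After six more applications of (1), the frame contains $S_{i+1}(e')$ for an entry $e'$ of the remaining set. This set is then included in $Z_{i+1}(e')$.
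\qed

\subsection{Proof of Proposition \ref{key}}

We may assume that $M\in\K$ has no twins. A nonempty set is \emph{tight} if each of its vertices splits it. The \emph{core} of a module is obtained by repeatedly deleting vertices that do not split the remaining set. It is empty or a tight module, and it contains every tight subset, in particular every $2\times2$ identity. Conversely, every tight set contains a $2\times2$ identity.

Two tight modules $W,W'$ that meet share an entry, by Lemma~\ref{contact}. Their union is thus a tight module. Suppose that they \emph{overlap}, i.e. they meet and are not nested. A vertex of $W\setminus W'$ splits $W$ but not $W\cap W'$, so $W\setminus W'$ contains an entry. The same holds for $W'\setminus W$. The rows of $W\setminus W'$ are constant on $W'$ and agree on any column of $W'\setminus W$, and likewise for columns. Hence $W\cup W'$ is a $\theta$-sum of $W\setminus W'$ and $W'$, for some $\theta$.

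The tight modules that overlap no other give a definable laminar family $\Lam$ of delay $0$. We verify the second condition of Lemma~\ref{gluing} for a non-singleton $A\in\Lam$.

\emph{Case 1: $A$ is a $\theta$-sum of several strong components $Z_1,\dots,Z_m$.} These are modules. We claim that a nonempty core $K$ of $Z_i$ belongs to $\Lam$. Suppose that a tight module $W$ overlaps $K$. Then $W\subseteq A$ and $W\not\subseteq Z_i$. Being tight, $W$ has an entry in the first and in the last component that it meets. So it has an entry in some $Z_j$ with $j\neq i$. The vertices of $Z_i\setminus W$ have the same values on $Z_i\cap W$ as on this entry. Thus $Z_i$ is a $\theta$-sum of $Z_i\cap W$ and $Z_i\setminus W$ in some order, a contradiction.

So $K$ lies in a child of $A$, and a sample of $A$ has at most two vertices in $K$. Without them, its trace on $Z_i$ has no $2\times2$ identity. By Lemma~\ref{sums}, the sample belongs to a fixed ideal.

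\emph{Case 2: $A$ is not such a sum.} Then $A$ is tight. Its maximal proper tight submodules are disjoint, since two that meet would make $A$ a sum. They are therefore its non-singleton children. Let $Q$ consist of the singleton children and of a $2\times2$ identity from each other child. We call these parts \emph{blocks}.

The matrix $Q$ has no twins. Indeed, a vertex of a $2\times2$ block splits that block, unlike the vertices outside it, and differs from the other vertex on its side of the block. A vertex separating two singleton children can be replaced by one in $Q$. Moreover, a tight module of $Q$ that is a union of blocks lifts to a tight module of $M$, by replacing blocks with children.

Choose any $r\in Q$, and let $G$ be its block. Take the core of a module of $Q$ avoiding $r$. If it is nonempty, add all blocks other than $G$ that it meets. This gives a tight module $Y$ of $Q$ avoiding $r$. If $Y$ misses $G$, its lift is a proper tight submodule of $A$, so $Y$ is one block. Otherwise $Y$ overlaps $G$. The lift of $Y\cup G$ then properly contains a child, so $Y\cup G=Q$. But then $Q$ is a sum of $Q\setminus G$ and $G$, and this sum lifts to $A$, which is excluded.

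Every module of $Q$ avoiding $r$ thus has a core of at most four vertices, and has no $2\times2$ identity once they are removed. Such matrices form an ideal. By Lemma~\ref{rooted}, $Q$ belongs to a fixed tame class.
\qed

\subsection{Proof of Lemma \ref{star}}

\paragraph{A model.}
Let $X=(x_l)$ be the star, and let $t_T$ be its common meet in the definable tree $T$. Let $N$ be the set of images of the nodes $t_T$ under definable functions. The terms of $X$ lie below distinct children of $t_T$, and $X$ is indiscernible over $N$.

If $T'$ refines $T$, then $t_T$ is a definable function of $t_{T'}$. Indeed, consider the pairs of elements that lie below distinct children of $t_{T'}$ and have, in these subtrees, the same type as the terms of $X$. By (C2), $t_T$ is the only $y$ that is the $T$-meet of every such pair whose two subtrees avoid $y$. So every finite part of $N$ consists of functions of a single $t_T$. Skolem functions then give $N\preceq\MM$. From now on, formulas and types are over $N$.

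Let $P$ be the set of elements with the type of $x_0$. Two elements of $P$ are \emph{apart} if they lie below distinct children of $t_T$ for every $T$.
\begin{description}
\item[(P1)] All pairs of elements that are apart have the same type.
\item[(P2)] Let the parameters of a formula $E(x,c)$ be functions of $t_T$, and let $c$ lie below $t_T$. In any family of pairwise apart elements $x$, all but at most two give the same value to $E(x,c)$.
\end{description}
For both statements, replace $t_T$ in the formula by the $T$-meet of its two arguments. The result is a binary relation without parameters, hence definable in some tree $T'$. Then apply (C2) at $t_{T'}$. The two exceptions in (P2) are the elements that share a child of $t_T$ or of $t_{T'}$ with $c$.

We use freely that finitely satisfiable types extend to larger sets, and that they are \emph{invariant}: if $B\perp A$ and two tuples from $A$ have the same type, they have the same type over $B$. Fix a global extension $q$ of the type of $x_0$ that is finitely satisfiable in $N$. A \emph{chain} is a sequence in which each term realises $q$ over the earlier ones. The terms of a chain are apart, because the child of $t_T$ above an element of $P$ is not in $N$. By (P1), any two elements that are apart form a chain.

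We first show that chains are totally indiscernible. Assume that they are not.

\paragraph{An approximate ultrametric.}
Let $m\geq2$ be the greatest length for which the type of a chain is invariant under all permutations. In a chain $(a_0,\dots,a_m)$, permuting the first $m$ terms preserves the type. So some permutation of the last $m$ terms changes the type, although it preserves the type of these $m$ terms. Hence the first term of a chain longer than $m$ is not finitely satisfiable over the others.

We claim that if $(x,\bar d)$ and $(x,\bar d')$ are chains of the same length greater than $m$, then
\begin{equation}\label{stationary}
B\perp x\bar d\ \text{ and }\ B\perp x\bar d'\quad\Longrightarrow\quad Bx\bar d\ \text{ and }\ Bx\bar d'\ \text{ have the same type.}
\end{equation}
Observe that $A\perp x$ and $c\perp x$ imply $Ac\perp x$, since in the second alternative of Proposition~\ref{nip}(3) we can satisfy $A$ and then $c$ in $N$. So $B\bar d\bar d'\perp x$. By extension, there is a chain $(x,\bar d'')$ of the same length such that $B\bar d\bar d'\perp x\bar d''$. By invariance, each element of $\bar d''$ has the type of $x$ over $\bar d$, so it is not finitely satisfiable over $\bar d$. Adding these elements one by one with Proposition~\ref{nip}(3) gives $B\perp x\bar d\bar d''$. Thus $Bx\bar d$ and $Bx\bar d''$ have the same type. The same argument applies to $\bar d'$, which proves (\ref{stationary}).

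If $(x,a,b)$ is a chain, then $(x,b,a)$ is not. Otherwise there would be arbitrarily long chains $(x,\bar d,a,b)$ and $(x,\bar d',b,a)$. By (\ref{stationary}), exchanging the last two terms of a chain would preserve its type. Then so would every adjacent transposition, contrary to our assumption. We can therefore choose a formula $\phi(x,a,b)$ that holds on chains and always implies $\neg\phi(x,b,a)$.

Next, let $x,a$ be apart, and let $b\in P$ satisfy $b\perp xa$. Extend $(x,a)$ to a long chain $(x,\bar d)$ with $b\perp x\bar d$, and choose a chain $(x,\bar d',b)$ of matching length. By (\ref{stationary}), $(x,a,b)$ is a chain. In particular $\phi(x,a,b)$ holds.

Now let $(x,z,z')$ be a chain, and let $v,w\in P$ be apart from $x$. Then
\begin{align}
\phi(x,v,z)\wedge\neg\phi(x,w,z')&\ \Longrightarrow\ \phi(x,v,w),\label{order}\\
\phi(x,v,z)&\ \Longrightarrow\ \neg\phi(z',v,x)\wedge\neg\phi(z',x,v).\label{deep}
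\end{align}
Indeed, $\phi(x,v,z)$ excludes $v\perp xz$, and $\neg\phi(x,w,z')$ excludes $z'\perp xw$. For (\ref{order}), Proposition~\ref{nip}(3) applied to $z'\perp xz$ gives $w\perp xz$, and applied again gives $w\perp xzv$. For (\ref{deep}), it gives $z'\perp xzv$. By (P1) and invariance, $\phi(z',v,x)$ and $\phi(z',x,v)$ are then equivalent, so both are false.

By compactness, (\ref{order}) and (\ref{deep}) hold for all $v,w$ in a set $U_x=\{w\mid\upsilon(x,w)\}$, where $\upsilon$ is a formula of the type in (P1). Choose $T$ such that the parameters of $\phi$ and $\upsilon$ are functions of $t_T$, and add to $\upsilon$ the condition that $t_T$ is the $T$-meet of $x$ and $w$.

\paragraph{Rounding.}
For $w\in U_x$, put $\Down(w)=\{v\in U_x\mid\phi(x,v,w)\}$. Define a strict partial order on $U_x$ by
\[
y\prec w\iff\Down(y)\cup\{y\}\subseteq\Down(w).
\]
Draw an arc $w\to y$ if no $u$ satisfies $y\prec u\prec w$. Any two vertices are adjacent, and in the finite structures every vertex is reachable from the maximal ones. By Lemma~\ref{distance}, the distance of $c$ from the maximal vertices, taken modulo $4$, is definable. Call it $E(x,c)$, and give $E(x,c)$ a fifth value when $c\notin U_x$. By (P1), $E$ takes one value $\lambda\in\mathbb Z/4\mathbb Z$ on all pairs that are apart.

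Choose a small set $C\supseteq N$ that realises all types of finite tuples, and contains $x$ and an infinite chain. Let $(z_i)_{i\in\mathbb Z}$ be a Morley sequence of $q$ over $C$. By (\ref{order}), $w\notin\Down(z_{i+1})$ implies $\Down(z_i)\subseteq\Down(w)$. It follows that $z_i\prec z_{i+1}$, and that $w\notin\Down(z_{i+1})$ implies $z_{i-1}\prec w$. It also follows that $w\in\Down(z_{i+1})$ implies $w\prec z_{i+2}$, since any $v\notin\Down(z_{i+2})$ then satisfies $\phi(x,w,v)$ and so is not in $\Down(w)$.

Keep every third term. Every $w\in U_x$ now satisfies $w\prec z_{i+1}$ or $z_i\prec w$. Consequently, if $w\not\prec z_{i+1}$ and $w\to y$, then $y\not\prec z_i$.

In a finite structure with such elements $z_0,\dots,z_6$, take a shortest path from the maximal vertices to $z_0$, and its last vertex $w\not\prec z_6$. The next four vertices exist, and each of them satisfies $z_1\prec c\prec z_6$. Their distances take all four residues. This conclusion is first-order, so it holds in $\MM$. We obtain $c$ with
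\[
z_1\prec c\prec z_6\qquad\text{and}\qquad E(x,c)=\lambda+2.
\]

The elements $z_1$ and $z_6$ have the same type over $C$, but $\phi(x,\cdot,c)$ separates them. As $C$ realises the type of $(x,c)$, invariance excludes $z_1z_6\perp Cc$. So $c\perp C$, by Proposition~\ref{nip}(3). Hence $E(x',c)=\lambda+2$ for all $x'$ in the infinite chain inside $C$. By (P2), $E(z_i,c)=\lambda+2$ for some $i>6$.

On the other hand, (\ref{deep}) for the chain $(x,z_6,z_i)$ shows that $c$ and $x$ are incomparable in the order attached to $z_i$. They are thus joined by arcs in both directions, and their distances differ by at most one. Since $E(z_i,x)=\lambda$, this is a contradiction.

\paragraph{Conclusion.}
Chains are therefore totally indiscernible, so $q$ is generically stable \cite[Section~2.2]{simon}. We use three consequences. The type $q$ is definable over $N$. Its Morley sequences over any set are totally indiscernible. For each formula there is a bound on the number of terms of a chain that satisfy an instance not belonging to $q$.

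If $x$ realises $q$ over each element of a set $B$, then it realises $q$ over $B$. To see this, take a Morley sequence of $q$ over $Bx$, insert $x$ in the middle, and apply Proposition~\ref{nip}(2). In particular, every sequence of pairwise apart elements is a chain. It now suffices to show that each $x_l$ realises $q$ over $b$, for then $X$ is a Morley sequence over $b$.

Suppose that $x_0$ does not. Since $q$ is definable, there is a formula $\psi(x,y)$, true of $(x_0,b)$, none of whose instances $\psi(\cdot,y)$ belongs to $q$. Each instance holds for boundedly many pairwise apart elements. By compactness, we can strengthen $\psi$ by a formula true on $P$, and choose $T$, so that for every $y$ only boundedly many children of $t_T$ have a solution of $\psi(\cdot,y)$ below them. We may take the parameters of $\psi$ to be functions of $t_T$.

Let $L(s,y)$ say that $\psi(\cdot,y)$ has a solution in the subtree $V_s$ of $T$, where the parameters are computed from the parent of $s$. This is a binary relation, hence arboreal. Let $s_l$ be the child of $t_T$ above $x_l$. It is defined in $T$ from $x_l$ and any other term of $X$. Now $L(s_0,b)$ holds, while $L(s_l,b)$ holds for only finitely many $l$. So $X$ is not tree-indiscernible over $b$, contrary to the hypothesis.
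\qed

\end{document}
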